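\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\newcommand{\ip}[1]{\langle #1 \rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\begin{document}

\title{Succinct polynomial evaluation via high rate local correction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every $\epsilon>0$ there is a $\delta>0$ with the following property. A polynomial of degree less than $n$ over any finite field $\F_q$ can be stored as its list of coefficients together with $O(n^{1-\delta}\log q)$ extra bits, so that its value at any point can be computed in time $n^\epsilon\polylog q$. The data structures of Kedlaya and Umans and of Bhargava, Ghosh, Kumar and Mohapatra use superlinear space. Our result answers, in the negative, a question of G\'al and Miltersen, who proposed showing that either the redundancy or the query time for this problem must be nearly linear. The method comes from high rate locally correctable codes: we store a word of rate close to $1$, and use fractal correction along curves to produce the symbols of a much longer word that is never written down.

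As an application, we obtain private information retrieval from an $n$-bit database with $O(n^{1-\delta})$ extra bits of storage and about $n^\epsilon$ server time. This holds unconditionally with a constant number of servers, and with one server under Ring-LWE.

Keywords: Polynomial evaluation, succinct data structures, local correction, lifting, private information retrieval
\end{abstract}

\tableofcontents

\section{Introduction}

We give a data structure that evaluates a polynomial after reading a tiny part of memory, and whose size exceeds that of the polynomial by only a lower order term. It works over every finite field, and it leaves the coefficients in their original form.

\subsection{Polynomial evaluation and succinct data structures}

In polynomial evaluation with preprocessing, we receive $f\in\F_q[X]$ of degree less than $n$ and store some representation of it. Later we receive $\alpha\in\F_q$ and must return $f(\alpha)$. The interesting case is $q\gg n$, say $q\approx n^2$. There are two obvious solutions. A table of all values is fast but has $q$ entries. The list of coefficients has optimal size, but every query reads all of it.

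If data of $N$ bits is stored in $N+\rho$ bits, we call $\rho$ the \emph{redundancy}. The structure is \emph{succinct} if $\rho=o(N)$. It is \emph{systematic} if it consists of the data itself and an additional string, the \emph{index}. We charge for every bit that a query reads, in the index as well as in the data.

\subsection{Previous work}

Polynomial evaluation is a standard test case for data structure lower bounds; see Miltersen~\cite{Mil95} and Larsen~\cite{Lar12}. G\'al and Miltersen~\cite{GM07} studied its succinct version in characteristic $2$. They proved that redundancy $\rho$ and $Q$ bit probes must satisfy $(\rho+1)Q=\Omega(N/\log N)$. They did not expect this to be tight, and posed the problem of proving that $Q<N/\polylog N$ forces $\rho>N/\polylog N$.

Kedlaya and Umans~\cite{KU11} showed that space $n^{1+\epsilon}\log^{1+o(1)}q$ allows query time $\polylog n\cdot\log^{1+o(1)}q$. They rewrite $f$ as a multivariate integer polynomial, tabulate it modulo many small primes, and answer by Chinese remaindering. For fixed characteristic and quasipolynomial $q$, Bhargava, Ghosh, Kumar and Mohapatra~\cite{BGKM22} gave an algebraic structure with space $n^{1+o(1)}$ and time $n^{o(1)}$. It tabulates derivatives over a subfield and interpolates along a curve. Both structures are larger than the data by an unbounded factor, so neither decides the question of~\cite{GM07}.

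The closest result on the succinct side is also in~\cite{BGKM22}. Building on Dvir and Liu~\cite{DL20}, it shows that square Vandermonde matrices over the same fields are not rigid: each is a sparse matrix plus one of rank $o(n)$. The rank bound there is $n^{1-o(1)}$, and such a decomposition does not by itself limit the number of probes to the low rank part. For the connections of rigidity with high rate local correction and with data structures, see~\cite{Dvi11} and~\cite{DGW19}.

\subsection{Our results}

Our main result, Theorem~\ref{thm:main}, is a deterministic systematic structure with an index of $O(n^{1-\delta}\log q)$ bits and query time $n^\epsilon\polylog q$. Here $\epsilon>0$ is arbitrary, $\delta>0$ depends only on $\epsilon$, and $q$ is unrestricted. So the lower bound proposed in~\cite{GM07} is false, even for systematic structures. The bound they proved forces $\delta\le\epsilon$, so $\delta$ must indeed depend on $\epsilon$. Our $\delta$ is far smaller than $\epsilon$.

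The index does not depend on the modulus. For example, an $n$-bit integer has a single index of $O(n^{1-\delta})$ bits with which its remainder modulo any $r$ can be found in time $n^\epsilon\polylog r$.

Our approach has a parallel in Guo's work on lifted codes~\cite{Guo13}, which extends~\cite{GKS13}. It shows that the rate $1/m!$ of $m$-variate Reed-Muller codes is not a necessary price for locality. One needs only that restrictions to some family of curves can be decoded. The curves may have high degree, and they may be applied recursively, as in the fractal correction of Ben-Sasson et al~\cite{BGKKS13}. Now the tables of Kedlaya and Umans are Reed-Muller codewords of low rate. We store a word of rate close to $1$ in their place, and run fractal correction \emph{at points outside its domain}. Over prime fields, which we need, lifting a Reed-Solomon code gains nothing~\cite{FS95}. Our stored words lie inside the lift of the univariate multiplicity code~\cite{Wu15,LW21}, and in fact in the subcode found by Kopparty, Saraf and Yekhanin~\cite{KSY14}.

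High rate alone is not enough, because there is one table for each of many primes. We apply the high rate construction to a constant number of variables, and take a tensor power. As in the rate analysis of~\cite{Guo13}, positions then split into independent blocks of digits, and the exceptional positions are exponentially rare. We store only those, and compute the others from the coefficients, which all the primes share. This step uses techniques from the non-rigidity of Kronecker products~\cite{AW17,Alm21,Kiv21}. To keep the primes of constant size we use prime power moduli, an idea of Bhargava, Ghosh, Z.~Guo, Kumar and Umans~\cite{BGGKU22}.

\subsection{Comparison of parameters}

In the table, $q=\poly(n)$ and space is measured in field elements.

\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
Structure & Characteristic & Space & Probes\\
\hline
Horner's rule & any & $n$ & $n$\\
\hline
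\cite{KU11} & any & $n^{1+\epsilon}$ & $\polylog n$\\
\hline
\cite{BGKM22} & fixed & $n^{1+o(1)}$ & $n^{o(1)}$\\
\hline
Theorem~\ref{thm:main} & any & $n+O(n^{1-\delta})$ & $n^\epsilon$\\
\hline
Theorem~\ref{thm:small} & fixed & $n+O(n/\log n)$ & $\exp(O(\sqrt{\log n\log\log n}))$\\
\hline
\end{tabular}
\end{center}

The structure of~\cite{KU11} remains faster when superlinear space is available. We know of no earlier structure, for general $q=\poly(n)$, with linear space and $n^\epsilon$ probes. The structure in the last row is not systematic, and its parameters are balanced as in~\cite{KMRS17}.

\paragraph{Organization.}
Sections~\ref{sec:prelim} and~\ref{sec:def} fix notation and define dictionaries. Section~\ref{sec:power} turns any dictionary of small excess into an index for its tensor powers. Section~\ref{sec:eval} gives the evaluation algorithms along curves, and Section~\ref{sec:base} uses them to build the dictionaries. Section~\ref{sec:constructions} proves the main theorems, and Section~\ref{sec:conclusion} lists open questions.

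\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation}

Logarithms are in base $2$, and $\N$ contains $0$. For $e\in\N^m$ put $|e|=\sum_i e_i$ and $X^e=\prod_i X_i^{e_i}$. Degree means total degree unless we say individual degree. The Hasse derivatives of $F$ are defined by
\[
F(X+Y)=\sum_e F^{(e)}(X)\,Y^e .
\]
We identify a polynomial with its coefficient vector. When $d$ and $M$ are understood, the \emph{evaluation vector} of $y=(y_1,\dots,y_M)$ is
\[
\nu(y)\triangleq (y^e)_{e\in\{0,\dots,d-1\}^M}.
\]
If $f$ has $Mg$ variables and individual degrees less than $d$, and we cut $x$ into blocks $y^{(1)},\dots,y^{(g)}$ of length $M$, then
\begin{equation}
\label{eq:tensor}
f(x)=\ip{f,\ \nu(y^{(1)})\otimes\dots\otimes\nu(y^{(g)})}.
\end{equation}

Let $H$ be the binary entropy function. We use the standard bounds $H(\beta)\le2\sqrt\beta$ and $\sum_{j\le\beta g}\binom gj\le2^{H(\beta)g}$ for $\beta\le1/2$. By the prime number theorem, for all sufficiently large $z$,
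\begin{equation}
\label{eq:primes}
\prod_{\ell<z,\ \ell\text{ prime}}\ell\ \ge\ 2^z .
\end{equation}

\subsection{Terminology}

A query algorithm has random access to the bits of the data and of the index. Its \emph{time} counts probes and bit operations. When we \emph{store} a collection of values, we put them in the index as a sorted list of key-value pairs. Keys and values will have $O(\log n)$ bits, so a lookup takes time $\polylog n$.

Implied constant factors may depend on the parameters that a statement fixes, such as $\epsilon$ and $d$. The exponents hidden by $\poly$ and $\polylog$ in our running times are absolute.

\section{Definitions}
\label{sec:def}

\subsection{Dictionaries}

\begin{definition}
A \emph{dictionary} for a set $\calA\subseteq\F^D$ consists of a basis $\calB$ of $\F^D$ and a list $\calE$ of \emph{extra} vectors. Its \emph{excess} is $|\calE|/D$. It has \emph{sparsity} $\sigma$ if every vector of $\calA$ is a linear combination of at most $\sigma$ vectors of $\calB\cup\calE$.
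\end{definition}

Dictionaries of small excess come from codes of high rate.

\begin{proposition}
\label{prop:code}
Let $\calA$ span $\F^D$, and let $\mathsf{Enc}:\F^D\to\F^S$ be linear. Suppose that for each $v\in\calA$, the functional $f\mapsto\ip{f,v}$ is a linear combination, over some extension of $\F$, of at most $\sigma$ coordinates of $\mathsf{Enc}$. Then $\calA$ has a dictionary of excess $S/D-1$ and sparsity $\sigma$.
\end{proposition}
\begin{proof}
View the coordinates of $\mathsf{Enc}$ as $S$ vectors of $\F^D$. A linear system over $\F$ that is solvable over an extension is solvable over $\F$, so each $v\in\calA$ is an $\F$-combination of at most $\sigma$ of them. In particular they span $\F^D$. Choose a basis among them and call the rest extra.
\end{proof}

\subsection{Jet tables}

\begin{definition}
The \emph{$s$-jet} of $F\in\F_\ell[X_1,\dots,X_m]$ at $y$ is the list $(F^{(e)}(y))_{|e|<s}$. The \emph{jet table} $J_s(F)$ consists of the $s$-jets at all $y\in\F_\ell^m$.
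\end{definition}

One jet has $\binom{s+m-1}{m}\le s^m$ entries, and the length of the table satisfies
\begin{equation}
\label{eq:jets}
|J_s(F)|\le\frac{((s+m)\ell)^m}{m!}.
\end{equation}
The tables with $\deg F<s\ell$ form the multiplicity code of~\cite{KSY14}. Its dimension is at least $(s\ell)^m/m!$, so its rate is close to $1$ when $s\gg m^2$.

\section{Powers of dictionaries}
\label{sec:power}

Nothing in this section involves polynomials. We fix $D\ge2$, let $g$ grow, and put $n=D^g$. The data is a vector $f\in\{0,1\}^n$ whose coordinates are the words in $[D]^g$.

We first treat a basis with no extra vectors. The argument follows~\cite{AW17,Alm21,Kiv21}. We include it because we must also count the probes to the index.

\begin{lemma}
\label{lem:square}
Fix a $D\times D$ integer matrix $B$. There is $\delta>0$ such that every $f$ has an index of $O(n^{1-\delta})$ bits, computable in time $n\poly(g)$, with which any entry of $B^{\otimes g}f$ can be computed in time $4^g\poly(g)$.
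\end{lemma}
\begin{proof}
By the Smith normal form, $B=E_L\cdots E_1$, where each $E_j$ is an integer matrix that is either diagonal or is the identity plus one off-diagonal entry. Put $f_0=f$ and $f_j=E_j^{\otimes g}f_{j-1}$, so that $f_L=B^{\otimes g}f$. All entries have $O(g)$ bits. Applying one tensor factor at a time computes all the $f_j$ in time $n\poly(g)$.

Choose $\tau\in(0,1/4)$ with $H(2\tau)\le1/L$. Call a word $x\in[D]^g$ \emph{typical} if the number of occurrences of each letter is within $\tau g$ of $g/D$. By Hoeffding's inequality, at most $2De^{-2\tau^2g}n$ words are atypical. Store $f_j(x)$ for all $j$ and all atypical $x$. This takes $O(n^{1-\delta})$ bits for some $\delta>0$.

To find $f_j(x)$, read the data if $j=0$, and read the index if $x$ is atypical. Otherwise \emph{expand} the call as follows. If $E_j$ is diagonal, then $f_j(x)$ is a known multiple of $f_{j-1}(x)$. If $E_j$ has off-diagonal entry $\lambda$ in position $(\alpha,\beta)$, then
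\[
f_j(x)=\sum_{I\subseteq\{i\,:\,x_i=\alpha\}}\lambda^{|I|}f_{j-1}(x^I),
\]
where $x^I$ is $x$ with the letters at positions in $I$ changed to $\beta$. Compute the terms recursively.

An expansion has at most $2^g$ terms. If $x$ and $x^I$ are both typical then $|I|\le2\tau g$, so at most $2^{H(2\tau)g}\le2^{g/L}$ of the terms are expanded in turn. The depth is at most $L$, so there are at most $L2^g$ expansions in all.
\end{proof}

Next we allow extra vectors. Although the dictionary is only given modulo a prime, the answers will be correct modulo a high power of that prime.

\begin{theorem}
\label{thm:power}
Fix a prime $\ell$, an integer $M\ge1$, and a set $\calA\subseteq\F_\ell^D$ with a dictionary of excess at most $4^{-M}$ and sparsity $\sigma\ge1$. There is $\delta>0$ such that every $f$ has an index of $O(n^{1-\delta})$ bits, computable in time $2^gn\poly(g)$, with the following property.

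Let $k=\ceil{g/M}$ and $v_1,\dots,v_g\in(\Z/\ell^k)^D$. Suppose all but at most $g/M$ of the $v_i$ reduce modulo $\ell$ to vectors of $\calA$. Then $\ip{f,v_1\otimes\dots\otimes v_g}\in\Z/\ell^k$ can be computed in time
\[
(8\sigma)^g\,n^{3/M}\poly(g).
\]
\end{theorem}
\begin{proof}
Choose integer representatives for the vectors of $\calB$ and $\calE$. Let $B$ be the matrix with rows $\calB$. Its determinant is prime to $\ell$, so $\calB$ is also a basis of $(\Z/\ell^k)^D$. An \emph{atom} is a tensor product of $g$ vectors from $\calB\cup\calE$, and its \emph{value} is its inner product with $f$ modulo $\ell^k$. An atom is \emph{pure} if it has no extra factor, and \emph{heavy} if it has at least $g/M$ extra factors.

The values of the pure atoms are the entries of $B^{\otimes g}f$ modulo $\ell^k$. For these we build the index of Lemma~\ref{lem:square}. We also store the values of all heavy atoms. Their number is at most
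\[
\sum_{I\subseteq[g],\ |I|\ge g/M}(4^{-M}D)^{|I|}D^{g-|I|}\ \le\ 2^g\,4^{-g}\,n\ =\ n^{1-1/\log D}.
\]
The values of all atoms can be computed in time $(2D)^g\poly(g)$, one factor at a time. This proves the claims about the index.

If an atom is not heavy, write each of its extra factors in the basis $\calB$. This expresses it by at most $D^{g/M}=n^{1/M}$ pure atoms. So the value of any atom is available in time $4^gn^{1/M}\poly(g)$.

Now consider the query. Whenever $v_i$ reduces to a vector of $\calA$, write $v_i=u_i+\ell w_i$, where $u_i$ is a combination of at most $\sigma$ dictionary vectors. Multiply out the tensor product, obtaining at most $2^g$ terms. A term with $k$ or more factors $\ell w_i$ is zero. In any other term, at most $(k-1)+g/M\le2g/M$ factors are not of the form $u_i$. Write those factors in the basis $\calB$. The term becomes a combination of at most $\sigma^gn^{2/M}$ atoms. The total time is $2^g\cdot\sigma^gn^{2/M}\cdot4^gn^{1/M}\poly(g)$.
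\end{proof}

\section{Evaluation algorithms}
\label{sec:eval}

In this section $\ell$ is a prime power and $F\in\F_\ell[X_1,\dots,X_m]$ has degree less than $s\ell$. A \emph{curve} is a tuple $\phi\in\F_\ell[T]^m$, and $F|_\phi\triangleq F(\phi(T))$. None of the linear maps below depends on $F$.

\subsection{One-shot evaluation}

\begin{lemma}
\label{lem:oneshot}
Suppose the coordinates of $\phi$ have degree at most $a$, where $a\ge1$. Then $F|_\phi$ is a linear function of the $as$-jets of $F$ at the points $\phi(c)$, $c\in\F_\ell$.
\end{lemma}
\begin{proof}
For each $c$ we have $F|_\phi=\sum_eF^{(e)}(\phi(c))\,(\phi(T)-\phi(c))^e$, and the term indexed by $e$ is divisible by $(T-c)^{|e|}$. So the $as$-jet at $\phi(c)$ gives $F|_\phi$ modulo $(T-c)^{as}$. Chinese remaindering gives $F|_\phi$ modulo $(T^\ell-T)^{as}$. This determines it, because $\deg F|_\phi<as\ell$.
\end{proof}

Taking $a=1$, the restriction of $F$ to a line is a linear function of at most $\ell s^m$ entries of $J_s(F)$.

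\subsection{Fractal evaluation}

To reach a point of an extension field we pass a curve of high degree through it, as in~\cite{BGKM22}. That curve needs longer jets than the table contains. Storing them would destroy the rate, so we recover them from a second level of curves, which are lines.

\begin{theorem}
\label{thm:fractal}
Let $\K$ be an extension of $\F_\ell$ of degree at most $a$, where $as\le\ell$. For each $x\in\K^m$, the value $F(x)$ is a $\K$-linear combination of at most $\ell^2(as^2)^m$ entries of $J_s(F)$.
\end{theorem}
\begin{proof}
Write $\K=\F_\ell(\theta)$ and $x=\phi(\theta)$, where $\phi$ has coordinates of degree less than $a$. Then $F(x)=F|_\phi(\theta)$. By Lemma~\ref{lem:oneshot}, it suffices to find the $as$-jets of $F$ at $\ell$ points of $\F_\ell^m$.

Let $y$ be one of these points, and fix $U\subseteq\F_\ell$ of size $as$. For every $v\in U^m$, recover $F(y+Tv)$ from at most $\ell s^m$ entries. Its coefficient of $T^j$ is $\sum_{|e|=j}F^{(e)}(y)v^e$. For $j<as$ this is a polynomial in $v$ of individual degrees less than $|U|$, so interpolation on $U^m$ gives its coefficients. Together these form the $as$-jet at $y$. In all we used at most $\ell\cdot(as)^m\cdot\ell s^m$ entries.
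\end{proof}

\section{Base dictionaries}
\label{sec:base}

Jet tables have high rate for polynomials of total degree about $s\ell$. Our polynomials have bounded individual degree, and this degree may be smaller than $\ell$. We remove the two mismatches in turn, without losing rate.

\subsection{From individual degree to total degree}

The next lemma is the usual triangulation of a cube into $m!$ simplices, applied to exponents. For a permutation $\pi$ of $[m]$, let
\[
Y_\pi(X)\triangleq\bigl(X_{\pi(1)},\ X_{\pi(1)}X_{\pi(2)},\ \dots,\ X_{\pi(1)}\cdots X_{\pi(m)}\bigr).
\]

\begin{lemma}
\label{lem:cut}
Every $m$-variate polynomial $f$ of individual degrees less than $d$ can be written as $f(X)=\sum_\pi f_\pi(Y_\pi(X))$, where each $f_\pi$ depends linearly on $f$ and has total degree less than $d$.
\end{lemma}
\begin{proof}
Assign each monomial $X^e$ to one $\pi$ with $e_{\pi(1)}\ge\dots\ge e_{\pi(m)}$. Put $e'_j=e_{\pi(j)}-e_{\pi(j+1)}$ for $j<m$, and $e'_m=e_{\pi(m)}$. Then $X^e=Y_\pi(X)^{e'}$ and $|e'|=e_{\pi(1)}<d$.
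\end{proof}

\subsection{Dictionaries over prime fields}

\begin{theorem}
\label{thm:base}
Fix $M\ge2$ and $\eta>0$. For every sufficiently large $d$ and every prime $\ell<d\log^3d$, the set $\calA=\{\nu(y):y\in\F_\ell^M\}$ has a dictionary of excess at most $\eta$ and sparsity $d^5$.
\end{theorem}

The point is that the dimension is $d^M$, while the exponent $5$ does not depend on $M$.

\begin{proof}
If $\ell\le d$, the vectors of $\calA$ are linearly independent, and we extend them to a basis. So assume $\ell>d$. Then $\calA$ spans, and we construct an encoding for Proposition~\ref{prop:code}. Put
\[
m=M-1,\qquad t=\ceil{\log^4d},\qquad s=\ceil{t(d+m)/\ell}\le2t .
\]
Asymptotic notation refers to $d\to\infty$ and is uniform in $\ell$.

\paragraph{Encoding.}
Let $f$ have $M$ variables and individual degrees less than $d$. Expand in the last variable and apply Lemma~\ref{lem:cut}:
\begin{equation}
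\label{eq:pieces}
f=\sum_{i<d}\sum_\pi X_M^i\,f_{i,\pi}\bigl(Y_\pi(X_1,\dots,X_m)\bigr).
\end{equation}
Group the $d\,m!$ polynomials $f_{i,\pi}$ into batches of size $t^m$, padding the last batch with zeros. Label the members of a batch as $h_j$, for $j\in\{0,\dots,t-1\}^m$, and interleave them:
\[
F(X)=\sum_jX^j\,h_j(X_1^t,\dots,X_m^t).
\]
Then $\deg F<tm+td\le s\ell$. The encoding of $f$ consists of the tables $J_s(F)$, one for each batch. It is linear in $f$.

\paragraph{Length.}
Since $\ell=o(td)$, we have $(s+m)\ell\le t(d+m)+(m+1)\ell=(1+o(1))td$. Also $t^m=o(d)$. By~\eqref{eq:jets}, the length is at most
\[
\ceil{\frac{d\,m!}{t^m}}\cdot(1+o(1))\frac{(td)^m}{m!}=(1+o(1))\,d^M .
\]

\paragraph{Sparsity.}
The prime $\ell$ exceeds $t$, so it does not divide $t$. Adjoin the $t$-th roots of unity to $\F_{\ell^2}$, obtaining a field $\K_0$ of degree at most $2t$ over $\F_\ell$. Let $\K$ be the extension of $\K_0$ of degree $t$. A $t$-th root of an element of $\K_0$ generates an extension of $\K_0$ of degree dividing $t$. Hence every nonzero element of $\F_{\ell^2}$ has $t$ distinct $t$-th roots in $\K$. With $a=2t^2$ we have $as\le4t^3\le\ell$. By Theorem~\ref{thm:fractal}, each value of $F$ on $\K^m$ is a combination of at most $\ell^2(as^2)^m=d^{2+o(1)}$ symbols of the encoding.

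Let $z\in\F_{\ell^2}^m$ have no zero coordinate. On the grid $\prod_i\{x\in\K:x^t=z_i\}$, the polynomial $F$ agrees with $\sum_jh_j(z)X^j$, which has individual degrees less than $t$. So each $h_j(z)$ is a linear combination of $t^m$ values of $F$.

Now let $y\in\F_\ell^m$ be arbitrary. For $c\in\F_{\ell^2}\setminus\F_\ell$, the point $y+c(1,\dots,1)$ has no zero coordinate. As $\deg h_j<d$, the values of $h_j$ at $d$ such points give $h_j(y)$ by interpolation in $c$.

Finally, \eqref{eq:pieces} expresses a value of $f$ on $\F_\ell^M$ by $d\,m!$ values of this kind. The number of symbols used is at most $d\,m!\cdot d\cdot t^m\cdot d^{2+o(1)}\le d^5$. Proposition~\ref{prop:code} completes the proof.
\end{proof}

\section{Explicit Constructions}
\label{sec:constructions}

We state the main theorem for rings $R=(\Z/r)[Y]/(E(Y))$, where $r\ge2$ and $E$ is monic of positive degree. These include every finite field and every $\Z/r$. An element of $R$ is written as $\deg E$ integers in $[0,r)$, in binary.

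\begin{theorem}
\label{thm:main}
For every $\epsilon>0$ there is $\delta>0$ such that the following holds for all $n$ and all such rings $R$, with $q=|R|$. Every $f\in R[X]$ of degree less than $n$ has an index of $O(n^{1-\delta}\log q)$ bits, computable in time $n^{1+\epsilon}\polylog q$. Given access to the coefficients and the index, a deterministic algorithm computes $f(\alpha)$, for any $\alpha\in R$, in time $n^\epsilon\polylog q$.
\end{theorem}

We derive it from a statement about exact evaluation in characteristic $0$.

\subsection{Arbitrary characteristic}

\begin{theorem}
\label{thm:integer}
Fix $\epsilon\in(0,1)$ and then any sufficiently large $d$. There is $\delta>0$ such that the following holds for all $m$, with $n=d^m$. Let $f\in\Z[X_1,\dots,X_m]$ have individual degrees less than $d$ and coefficients in $\{0,1\}$. Then $f$ has an index of $O(n^{1-\delta})$ bits, computable in time $O(n^{1+\epsilon})$, with which, for every $b\ge1$, the value $f(x)$ can be computed in time $n^\epsilon\poly(b)$ in each of these cases:
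\begin{enumerate}
\item the $x_i$ are integers in $[0,2^b)$;
\item the $x_i\in\Z[Y,Z]$ have degree at most $b$ and coefficients in $[0,2^b)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $M=\ceil{11/\epsilon}$, $D=d^M$ and $h_*=\ceil{2\log d}$. Throughout, $d$ is large in terms of $M$. Adding fewer than $M$ unused variables changes $n$ by a constant factor, and the new zero coefficients need not be stored. So assume $m=Mg$ and $n=D^g$.

\paragraph{The index.}
For each prime $\ell<d\log^3d$, take the dictionary of Theorem~\ref{thm:base} with $\eta=4^{-M}$, and build the index of Theorem~\ref{thm:power}. There are constantly many primes. So the total size is $O(n^{1-\delta})$ for some $\delta>0$, and the time is $2^gn\poly(g)=O(n^{1+\epsilon})$.

\paragraph{Queries.}
A \emph{query of height $h$} is a tensor $v=v_1\otimes\dots\otimes v_g$ with two kinds of factors. A \emph{tame} factor is $\nu(y)$ for an integer point $y\in[0,2^h)^M$. A \emph{wild} factor is a standard basis vector of $\Z^D$. For $h\ge h_*$, the entries of each factor are nonnegative and have sum at most $d^M2^{h(d-1)M}<2^{hdM}$. Therefore
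\begin{equation}
\label{eq:size}
0\le\ip{f,v}<2^{hdMg}.
\end{equation}
By~\eqref{eq:tensor}, case 1 asks for $\ip{f,v}$, where $v$ has height $b$ and no wild factors.

\paragraph{Small height.}
Suppose $v$ has height at most $h_*$ and at most $g/M$ wild factors. For each prime $\ell<d\log^3d$, Theorem~\ref{thm:power} gives $\ip{f,v}$ modulo $\ell^{\ceil{g/M}}$. By~\eqref{eq:primes}, the product of these moduli is at least $2^{(g/M)d\log^3d}$. This is at least $2^{h_*dMg}$, since $\log^3d\ge M^2h_*$. By~\eqref{eq:size}, Chinese remaindering gives the exact integer $\ip{f,v}$. The time is
\begin{equation}
\label{eq:leaf}
(8d^5)^g\,n^{3/M}\poly(g).
\end{equation}

\paragraph{Reducing the height.}
Suppose $v$ has height $h>h_*$. Put
\[
k=\ceil{g/h},\qquad h'=\ceil{\log(dMh^2)} .
\]
Since $h>2\log d$ and $d$ is large, $h'\le h/2+\log M+2\log h+1\le2h/3$. By~\eqref{eq:primes}, the product of $\ell^k$ over the primes $\ell<2^{h'}$ is at least $2^{kdMh^2}\ge2^{hdMg}$. So it suffices to find $\ip{f,v}$ modulo each such $\ell^k$.

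Fix $\ell$. Write each tame factor as $\nu(y)=\nu(y\bmod\ell)+\ell w$ with $w\in\Z^D$, and multiply out. Modulo $\ell^k$, only the terms with at most $k-1\le g/h$ factors $\ell w$ survive. Expand those factors in the standard basis. This writes $v$, modulo $\ell^k$, as an integer combination of at most $2^{H(1/h)g}D^{g/h}$ queries of height $h'$. Each has at most $g/h$ more wild factors than $v$. We answer these queries exactly, by recursion. Counting all primes, the number of recursive calls is at most
\[
2^{h'}\cdot2^{H(1/h)g}\cdot n^{1/h}.
\]

\paragraph{Total cost.}
If $b\le h_*$, no reduction is needed. Otherwise let $b=h_0>h_1>\dots>h_J$ be the successive heights, where $h_J$ is the first that is at most $h_*$. They decrease by a factor of at least $3/2$ at each step. Hence
\[
\sum_{j<J}\frac1{h_j}\le\frac3{h_*}\le\frac1M,\qquad
\sum_{j<J}H(1/h_j)\le\frac{11}{\sqrt{h_*}}\le1,\qquad
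\sum_{j=1}^Jh_j\le3h_1 .
\]
The first bound shows that no query ever has more than $g/M$ wild factors, so the small height case applies at the leaves. The three bounds together show that each level of the recursion has at most $2^{3h_1}2^gn^{1/M}=O(b^6)\,2^gn^{1/M}$ calls. Forming a call and using its answer take time $\poly(g,b)$. By~\eqref{eq:leaf}, and since $d^g=n^{1/M}$, the total time is at most
\[
(16d^5)^g\,n^{4/M}\poly(g,b)\le n^{10/M}\poly(g,b).
\]
As $10/M<\epsilon$ and $g=O(\log n)$, this proves case 1.

In case 2, the polynomial $f(x)\in\Z[Y,Z]$ has nonnegative coefficients. Their sum is at most $n\bigl((b+1)^22^b\bigr)^{dm}<2^u$, for a known $u=O(mb)$. Its degree in $Y$ is less than $u'=dmb+1$. So its coefficients can be read off as the base $2^u$ digits of its value at $Y=2^u$, $Z=2^{uu'}$. That value is an instance of case 1 with inputs of $\poly(m,b)$ bits, so the time is again $n^{10/M}\poly(g,b)$.
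\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\epsilon<1$. Fix $d$ and $\delta$ from Theorem~\ref{thm:integer} applied with $\epsilon/2$, and let $m$ be least with $d^m\ge n$. Separate the bits of the coefficients, and write exponents in base $d$. This gives
\[
f(X)=\sum_{i<\deg E}\ \sum_{j<\ceil{\log r}}2^jY^i\,f_{ij}\bigl(X,X^d,\dots,X^{d^{m-1}}\bigr),
\]
where each $f_{ij}$ has individual degrees less than $d$, and each of its coefficients is either a bit of the data or a padding zero. There are at most $2\log q$ pairs $(i,j)$. The index of $f$ consists of the indices of all the $f_{ij}$.

Given $\alpha$, compute $\alpha,\alpha^d,\dots,\alpha^{d^{m-1}}$ in $R$, and regard their representations as elements of $\Z[Y]$. Evaluate each $f_{ij}$ at this point, using case 2 with $b=O(\log q)$. Reduce the results modulo $(r,E)$ and combine them by the formula above. The time is $n^{\epsilon/2}\poly(\log n,\log q)$.
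\end{proof}

\paragraph{Explicitness of the structure.}
The dictionaries and the factorizations in Lemma~\ref{lem:square} have size depending only on $\epsilon$, and are found by linear algebra. The index of $f_{ij}$ does not refer to $R$. Applying this to the binary digits of an integer, with $\alpha=2$, gives the claim about remainders in the introduction.

\subsection{Fixed characteristic}

In fixed characteristic we may choose $\ell$ to suit the degree. If the structure need not be systematic, fractal evaluation then gives an explicit subpolynomial bound.

\begin{theorem}
\label{thm:small}
Fix a prime $p$ and a constant $C$, and let $q=p^a$ with $a\le\log^Cn$. The polynomials of degree less than $n$ over $\F_q$ have an $\F_p$-linear encoding by $(1+O(1/\log n))\,an$ symbols of $\F_p$, such that each value on $\F_q$ is determined by a fixed set of $\exp(O(\sqrt{\log n\log\log n}))$ symbols.
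\end{theorem}
\begin{proof}
By treating the $a$ coordinates of the coefficients separately, it suffices to encode $f\in\F_p[X]$ by $(1+O(1/\log n))n$ symbols. Assume $n$ is large, and set
\[
u=\ceil{\sqrt{\log n\log\log n}},\quad \ell=p^u,\quad s=\ceil{\log^2n},\quad d=s\ell,\quad m=\lfloor\log_dn\rfloor-1 .
\]
Then $m\le\sqrt{\log n/\log\log n}$ and $d\le n/d^m<d^2$. Cut $f$ into at most $d^2$ blocks of $d^m$ consecutive coefficients. Up to a power of $X$, each block is a polynomial of individual degrees less than $d$ in $X,X^d,\dots,X^{d^{m-1}}$. Fix an $\F_p$-basis $\omega_1,\dots,\omega_u$ of $\F_\ell$, and combine each group of $u$ blocks $f_1,\dots,f_u$ into $G=\sum_j\omega_jf_j$, padding with zeros. Apply Lemma~\ref{lem:cut} to $G$, and store the $m!$ tables $J_s(G_\pi)$. By~\eqref{eq:jets}, the number of $\F_p$-symbols is at most
\[
(n+ud^m)(1+m/s)^m=(1+O(1/\log n))\,n .
\]

The field $\K$ generated by $\F_\ell$ and $\F_q$ has degree at most $a$ over $\F_\ell$, and $as\le\ell$. By Theorem~\ref{thm:fractal}, a value of $G$ on $\K^m$ needs at most $u\,m!\,\ell^2(as^2)^m=2^{O(u)}$ symbols. Let $\psi$ be the automorphism $z\mapsto z^p$ of $\K$. For $x\in\K^m$ and $0\le i<u$,
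\[
\psi^i\bigl(G(\psi^{-i}x)\bigr)=\sum_j\psi^i(\omega_j)f_j(x).
\]
The Moore matrix $(\psi^i(\omega_j))$ is invertible, so $u$ values of $G$ determine every $f_j(x)$. Doing this for all groups, at $x=(\alpha,\alpha^d,\dots,\alpha^{d^{m-1}})$, gives $f(\alpha)$ from $2^{O(u)}$ symbols.
\end{proof}

\subsection{Private information retrieval}

In private information retrieval (PIR) with preprocessing~\cite{BIM04}, each server holds an $n$-bit database and an index. A client must learn one bit without revealing its position to any single server. The protocols with polynomial savings in server time in~\cite{BIM04,LMW23,HR25} use superlinear storage.

For one server we use the following result of Lin, Mook and Wichs~\cite{LMW23}. Assume their Ring-LWE assumption, and take a security parameter $\lambda$, a prime $d$, and bounds $\Delta,n$. There is an efficient, semantically secure encryption scheme with plaintexts in $\F_d$ and ciphertexts in a ring $R=(\Z/r)[Y,Z]/(E_1(Y),E_2(Z))$, where $E_1,E_2$ are monic and $\log|R|=\poly(\lambda,\Delta,\log d,\log n)$. It comes with a public map $\iota:\F_d\to R$. If $f$ is a polynomial over $\F_d$ of degree less than $\Delta$ with at most $n$ terms, then applying $\iota$ to its coefficients and evaluating at encryptions of $x_1,\dots,x_m$ gives an element that decrypts to $f(x)$.

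\begin{corollary}
For every $\epsilon>0$ there is $\delta>0$ such that PIR is possible with an index of $O(n^{1-\delta})$ bits in each of these settings:
\begin{enumerate}
\item a constant number of servers, perfect privacy, and time and communication $O(n^\epsilon)$;
\item one server, privacy under Ring-LWE, and time and communication $n^\epsilon\poly(\lambda)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Assume $\epsilon<1$ and fix a large prime $d$. Pad the database to a function $z:\F_d^m\to\{0,1\}$. Let $f$ be the polynomial over $\F_d$ of individual degrees less than $d$ that agrees with $z$. Its coefficient vector is $B^{\otimes m}z\bmod d$, where the integer matrix $B$ reduces to the inverse Vandermonde matrix. By Lemma~\ref{lem:square}, an index for $z$ gives each coefficient in time $4^m\poly(m)$.

For $c\in\{0,\dots,d-1\}$, let $f_c\in\Z[X_1,\dots,X_m]$ be the sum of the monomials whose coefficient in $f$ is $c$. Add the index of Theorem~\ref{thm:integer}, with $\epsilon/2$, for each $f_c$. A server can now evaluate every $f_c$ over $\Z[Y,Z]$ in time $4^mn^{\epsilon/2}\poly(m,b)$.

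For part 2, take $\Delta=dm$. The client encrypts the coordinates of its position $x\in\F_d^m$. The server evaluates $\sum_c\iota(c)f_c$ at the ciphertexts, and the client decrypts.

For part 1 we use the protocol of Woodruff and Yekhanin~\cite{WY07}. The client picks a uniform $y\in\F_d^m$ and sends the uniformly distributed point $x+jy$ to server $j\in\F_d^*$. The server returns the $(m+1)$-jet of $f$ at that point, which has at most $4^m$ entries. As in Lemma~\ref{lem:oneshot}, the replies determine $f(x+Ty)$, whose degree is less than $(m+1)(d-1)$. Setting $T=0$ gives $z(x)$.

To find the jet at $w\in\{0,\dots,d-1\}^m$, the server lets $\hat f=\sum_cc\,f_c$ and computes $\hat f(w+Yv)\in\Z[Y]$ for all $v\in\N^m$ with $|v|\le m$. These at most $4^m$ points $v$ form an interpolating set for rational polynomials of degree at most $m$. The coefficient of $Y^i$ is $\sum_{|e|=i}\hat f^{(e)}(w)v^e$, so linear algebra gives the jet of $\hat f$, and reduction modulo $d$ gives that of $f$.

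In both parts the overhead is $2^{O(m)}=n^{O(1/\log d)}$, with an absolute constant in the exponent. This is at most $n^{\epsilon/2}$ when $d$ is large.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

We showed that polynomial evaluation over every finite field can be done in time $n^\epsilon$ with an index polynomially smaller than the data. The role of high rate local correction was to supply, from a word barely longer than the message, any symbol of a much longer evaluation table.

Three questions remain. First, what is the best $\delta$ for a given $\epsilon$? We have shown that it is positive, and it is at most $\epsilon$ by~\cite{GM07}. Second, can linear space be combined with the polylogarithmic query time of~\cite{KU11}? Third, Theorem~\ref{thm:integer} needs the individual degree to be a large constant. This costs nothing for univariate polynomials, where we choose $d$, but we do not know whether the theorem holds for multilinear polynomials.

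\end{document}
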